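\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{ThmHPS}{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Plaque Expansivity and Persistence of\\ Normally Hyperbolic Laminations by Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

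\begin{abstract}
A normally hyperbolic lamination is plaque expansive if two pseudo-orbits that jump only along the leaves cannot stay close forever without running through the same plaques. Hirsch, Pugh and Shub proved that such a lamination persists under perturbation. We show that plaque expansivity is not automatic, even when the leaves are one dimensional: every closed manifold of dimension at least five carries a $C^\infty$ diffeomorphism with a locally maximal, dynamically coherent, normally hyperbolic lamination by curves that is not plaque expansive. We also show that plaque expansivity is necessary for the persistence of any dynamically coherent, normally hyperbolic lamination by invariantly oriented curves. As applications we obtain a normally hyperbolic lamination by curves that does not survive $C^\infty$ small perturbations, and a characterization of the persistent one dimensional center foliations with an invariant orientation.
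\end{abstract}

\section{Introduction}

This paper is about the role of plaque expansivity in the persistence of normally hyperbolic laminations, in the lowest dimension in which it is an issue, that of one dimensional leaves.

The theory of normal hyperbolicity is due to Hirsch, Pugh and Shub (\cite{HPS0}, \cite{HPS}). Partial hyperbolicity, where the center bundle need not be integrable, goes back to Brin and Pesin (\cite{BP}). Accounts of both subjects can be found in \cite{Pesin}, \cite{HHU} and \cite{HP}.

The persistence of a hyperbolic set is classically proved in two steps. Shadowing produces a semiconjugacy, and expansivity shows that it is one to one. The first step extends to a diffeomorphism $f$ that is normally hyperbolic at a lamination of a compact set $\Lambda$. For every $g$ that is $C^1$-close to $f$ there is a continuous map $h:\Lambda\to M$ near the inclusion such that
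\begin{equation}\label{conj}
g\circ h=h\circ g_*,
\end{equation}
where $g_*:\Lambda\to\Lambda$ differs from $f$ by a short motion along the leaves (\cite{HPS}, \cite{Berger}). For the second step Hirsch, Pugh and Shub introduced a further hypothesis, \emph{plaque expansivity}, and two questions about it arose. Does it follow from normal hyperbolicity? A positive answer is often called the plaque expansivity conjecture; for laminations the question is stated in \cite[Section 2.4]{Berger} and \cite[Question 1.4]{HP}. Is it necessary for persistence? This is asked in \cite{Berger2} and \cite[Section 1.4]{Potrie}.

In this paper we address both questions for laminations by curves. In Theorem A we answer the first one in the negative. The example is a $C^\infty$ diffeomorphism, it exists on every closed manifold of dimension at least five, and it can be made $r$-normally hyperbolic for any given $r$. The laminated set is locally maximal and the lamination is dynamically coherent. Since hyperbolic sets are expansive, the dimension of the leaves cannot be lowered. In Theorem B we answer the second question in the positive for dynamically coherent laminations by invariantly oriented curves.

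As applications, we find that the lamination of Theorem A is destroyed by arbitrarily $C^\infty$ small perturbations (Theorem C), so the extra hypothesis cannot be removed from the persistence theorem. We also find that for an invariantly oriented one dimensional center foliation, plaque expansivity, $C^1$-persistence and $C^r$-persistence are all equivalent (Theorem D). We stress that our example has totally disconnected transversals. We do not decide whether a one dimensional center foliation of a whole closed manifold can fail to be plaque expansive.

The earlier results on the first question that we have found are all positive. Plaque expansivity holds for $C^1$ foliations (\cite{HPS}), when the dynamics along the leaves is Lyapunov stable in both time directions (\cite{HHU}), for uniformly compact center foliations (\cite{Carrasco}, \cite{BB}), and when the strong foliations are quasi-isometric (\cite{Ham}). In center dimension one it holds for discretized Anosov flows (\cite{Mart}). A proof for all center foliations was announced in the preprint \cite{Kr}, but later papers such as \cite{HP} and \cite{PS} list the problem as open.

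Our example is a suspension of a two dimensional shift of finite type. One layer of the shift is an additive cellular automaton, an algebraic system of the kind introduced by Ledrappier (\cite{Led}), and we use its well known behavior at powers of two (\cite{MOW}). This layer drives the motion along the leaves. A second layer hides a symbol far away, in such a way that every true orbit passes it at some time, while a pseudo-orbit with tiny jumps avoids it. The finite coding argument in Lemma~\ref{Lcode} is that of Boyle and Lind (\cite{BL}). The model is embedded by means of invariant graphs given by geometric series, as in \cite{HHU2}, together with a general position argument from \cite{SYC}. For Theorem B we push $f$ along the oriented center direction, a perturbation used by Gan and Shi (\cite{GS}) for closing orbits. We measure its effect with the linearized equation of Hu and Zhu (\cite{HZ}) and of Hu, Zhou and Zhu (\cite{HZZ}), in which a displacement in $E^s\oplus E^u$ and a center correction are joint unknowns; see also \cite{KT}.

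Section~\ref{DSN} contains the definitions and the precise statements. The example is constructed in Section~\ref{SEx}, where Theorem A is proved. Section~\ref{SNec} is devoted to Theorem B and is independent of Section~\ref{SEx}. Theorem C and Theorem D are derived in Section~\ref{SApp}.

\section{Definitions, statement of results and notation}\label{DSN}

Throughout, $M$ is a closed $C^\infty$ Riemannian manifold with distance $d$, and $\Diff^r(M)$ is its group of $C^r$ diffeomorphisms with the $C^r$ topology.

A \emph{lamination by $C^r$ curves} is a partition $\cL$ of a compact set $\Lambda\subset M$ into injectively immersed connected curves, the \emph{leaves}, with the following local structure. Each point has a neighborhood in $\Lambda$ that is parametrized homeomorphically by $I\times Y$, with $I$ an interval and $Y$ compact. Each $I\times\{y\}$ is sent into a leaf by a $C^r$ immersion, and its derivatives up to order $r$ are continuous on $I\times Y$. The images of the sets $I\times\{y\}$ are the \emph{plaques}. We always assume that the leaves carry a continuous unit tangent field $e$. We denote by $\varphi_t$ the flow on $\Lambda$ that moves along the leaves with velocity $e$, and we put $\cL_\ve(p)=\{\varphi_t(p):|t|\le\ve\}$.

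Let $f$ be a diffeomorphism that preserves $\Lambda$ and permutes the leaves. If it preserves their orientation, we call $\cL$ \emph{invariantly oriented}. We say that $f$ is \emph{$r$-normally hyperbolic} at $\cL$ if there are an invariant continuous splitting $T_\Lambda M=E^s\oplus\R e\oplus E^u$ and a number $\nu\in(0,1)$ such that, for a suitable Riemannian metric,
$$
\|Df\,v^s\|<\nu\min\{1,\|Df\,e\|^r\},\qquad
\|Df\,v^u\|>\nu^{-1}\max\{1,\|Df\,e\|^r\}
$$
for all unit vectors $v^s\in E^s$ and $v^u\in E^u$ at any point of $\Lambda$. For $r=1$ we just say \emph{normally hyperbolic}.

In this case each $p\in\Lambda$ has strong stable and unstable discs $W^s_\rho(p)$ and $W^u_\rho(p)$ of small radius $\rho$. They depend continuously on $p$, and $f^{-1}W^u_\rho(p)\subset W^u_{\nu\rho}(f^{-1}p)$. The unions $W^{cs}_\rho(p)$ and $W^{cu}_\rho(p)$ of these discs over $\cL_\rho(p)$ are $C^1$ discs tangent at $p$ to $E^s\oplus\R e$ and $\R e\oplus E^u$ (\cite[Theorem 6.1]{HPS}). We write ``$\loc$'' for a fixed small radius. Following \cite{PSW}, we call $\cL$ \emph{dynamically coherent} if for all $p,q\in\Lambda$ the set $W^{cu}_\loc(p)\cap W^{cs}_\loc(q)$ is, near each of its points, an arc of a leaf. The set $\Lambda$ is \emph{locally maximal} if it contains every full orbit that lies in a sufficiently small neighborhood of it.

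\begin{definition}
A \emph{center $\ve$-pseudo-orbit} is a sequence $(p_n)_{n\in\Z}$ in $\Lambda$ with $p_{n+1}\in\cL_\ve(f(p_n))$ for all $n$. The lamination is \emph{plaque expansive} if for every $\rho>0$ there is $\ve>0$ such that any two center $\ve$-pseudo-orbits with $\sup_n d(p_n,q_n)\le\ve$ satisfy $q_0\in\cL_\rho(p_0)$.
\end{definition}

\begin{ThmA}
Let $\dim M\ge5$ and $1\le r<\infty$. There exist $f\in\Diff^\infty(M)$, isotopic to the identity, and an invariantly oriented lamination $\cL$ of a compact set $\Lambda$ by $C^r$ curves, with the following properties.
\begin{enumerate}
\item[{\rm(a)}] $f$ is $r$-normally hyperbolic at $\cL$.
\item[{\rm(b)}] $\Lambda$ is locally maximal and $\cL$ is dynamically coherent.
\item[{\rm(c)}] For every $\ve>0$ there are center $\ve$-pseudo-orbits $(p_n)$ and $(q_n)$ such that $\sup_n d(p_n,q_n)\le\ve$, while $p_0$ and $q_0$ lie on different leaves.
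\end{enumerate}
In particular, $\cL$ is not plaque expansive.
\end{ThmA}

We now turn to persistence.

\begin{definition}
An \emph{$\eta$-continuation} of $\cL$ for a diffeomorphism $g$ is a continuous injective map $h:\Lambda\to M$ such that $g(h(\Lambda))=h(\Lambda)$ and, with $g_*=h^{-1}\circ g\circ h$,
$$
d(h(p),p)\le\eta,\qquad g_*(p)\in\cL_\eta(f(p))\qquad\text{for all } p\in\Lambda.
$$
For $f\in\Diff^r(M)$, the lamination is \emph{$C^r$-persistent} if for every $\eta>0$, all $g$ in some $C^r$ neighborhood of $f$ admit an $\eta$-continuation.
\end{definition}

\begin{remark}
The usual definition (\cite[Section 2.2]{Berger}) asks in addition that $h$ be close to the inclusion in a differentiable sense along the leaves. Our weaker requirement makes Theorem B and Theorem C stronger.
\end{remark}

The persistence theorem (\cite[Section 7]{HPS}, \cite[Theorem 0.2]{Berger}) gives the following.

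\begin{ThmHPS}[Hirsch, Pugh and Shub]
A compact, normally hyperbolic, plaque expansive lamination is $C^1$-persistent.
\end{ThmHPS}

Our second result is a converse to it.

\begin{ThmB}
Let $f\in\Diff^r(M)$, $1\le r\le\infty$, be normally hyperbolic at a dynamically coherent, invariantly oriented lamination $\cL$ by curves. If $\cL$ is $C^r$-persistent, then it is plaque expansive.
\end{ThmB}

We record two applications.

\begin{ThmC}
Let $f$ and $\cL$ be as in Theorem A. There is $\eta>0$ such that $f$ is a $C^\infty$ limit of diffeomorphisms that admit no $\eta$-continuation of $\cL$.
\end{ThmC}

Recall that a partially hyperbolic diffeomorphism is dynamically coherent if it has invariant foliations tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. Their intersection is the center foliation.

\begin{ThmD}
Let $f\in\Diff^r(M)$, $1\le r\le\infty$, be a dynamically coherent partially hyperbolic diffeomorphism whose center foliation $\mathcal W^c$ is one dimensional and invariantly oriented. The following are equivalent.
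\begin{enumerate}
\item[{\rm(a)}] $\mathcal W^c$ is plaque expansive.
\item[{\rm(b)}] $\mathcal W^c$ is $C^1$-persistent.
\item[{\rm(c)}] $\mathcal W^c$ is $C^r$-persistent.
\end{enumerate}
When they hold, every $g$ that is $C^1$-close to $f$ has a $C^1$-persistent center foliation leaf conjugate to $\mathcal W^c$.
\end{ThmD}

The following notation is used in Section~\ref{SNec}. We extend $e$, $E^s$ and $E^u$ continuously to a neighborhood of $\Lambda$, and write tangent vectors there as $\zeta=\zeta^s+\zeta^ce+\zeta^u$. For nearby points we put $[z,z']=\exp_z^{-1}z'$. Once a number $\delta>0$ has been fixed, we write
$$
z\xrightarrow{\ t\ }z'\qquad\text{if}\qquad \|[z,z']-te(z)\|\le\delta|t|.
$$

\section{Failure of plaque expansivity}\label{SEx}

\subsection{The model}

We regard a site $(n,j)\in\Z^2$ as a time $n$ and a position $j$. Let $X$ be the compact space of all configurations $x=(y,\alpha,\beta):\Z^2\to\F_2^3$ that satisfy, at every site,
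\begin{equation}\label{rule1}
y(n+1,j)=y(n,j-1)+y(n,j)+y(n,j+1)
\end{equation}
and
\begin{equation}\label{rule2}
\bigl(\alpha(n,j+1),\,\beta(n+1,j)\bigr)=
\begin{cases}
\bigl(\alpha(n,j),\,\beta(n,j)\bigr)&\text{if } y(n,j)=1,\\
\bigl(\beta(n,j),\,\alpha(n,j)\bigr)&\text{if } y(n,j)=0.
\end{cases}
\end{equation}
Think of $\alpha(n,j)$ as a label on the edge from $(n,j-1)$ to $(n,j)$, and of $\beta(n,j)$ as a label on the edge from $(n-1,j)$ to $(n,j)$. The function $y$ groups the edges into bi-infinite oriented paths, which go straight at sites with $y=1$ and turn at sites with $y=0$. We call these paths \emph{wires}. Rule \eqref{rule2} says exactly that the label is constant along each wire.

Let $(Tx)(n,j)=x(n+1,j)$ and $(\Sigma x)(n,j)=x(n,j+1)$. Let $Z$ be the quotient of $X\times\R$ by $(x,s+1)\sim(\Sigma x,s)$, and denote its points by $[x,s]$. It is a compact space whose leaves are the curves $s\mapsto[x,s]$. We put $\theta[x,s]=s \bmod 1$.

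Take a $C^\infty$ function $\chi:\R\to[0,1]$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Identifying $\F_2$ with $\{0,1\}\subset\R$, set
$$
\tau(x,s)=\kappa\sum_{j\in\Z}y(0,j)\,\chi(s-j),
$$
where $\kappa>0$ is so small that $\tau\le1/2$ and $|\partial_s\tau|\le1/2$. Since $\tau(\Sigma x,s)=\tau(x,s+1)$, the formula
$$
G[x,s]=[Tx,\,s-\tau(x,s)]
$$
defines a homeomorphism of $Z$. It maps leaves to leaves, with derivative in $[1/2,3/2]$. We have $G^n[x,s]=[T^nx,s_n]$, where
\begin{equation}\label{traj}
s_0=s,\qquad s_{n+1}=s_n-\tau(T^nx,s_n)\quad(n\in\Z).
\end{equation}
We call $(s_n)$ the \emph{trajectory} of $(x,s)$. It does not depend on $\alpha$ and $\beta$.

\begin{proof}[Proof of Theorem A]
Lemma~\ref{Lreal} below provides an integer $m$, a diffeomorphism $f$ and an embedding $\Phi:Z\to M$ with $f\circ\Phi=\Phi\circ G^m$, such that the image lamination satisfies (a) and (b).

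For $k\ge2$ take $x$, $x'$ and $(t_n)$ from Lemma~\ref{Lpseudo} below, and put
$$
p_n=\Phi[T^{mn}x,t_{mn}],\qquad q_n=\Phi[T^{mn}x',t_{mn}].
$$
Since $G$ and $\Phi$ are Lipschitz along the leaves, both sequences are center pseudo-orbits of $f$ with jumps $O(2^{-k})$. The configurations $T^{mn}x$ and $T^{mn}x'$ coincide on $\{|j|<2^k\}$, and $\Phi$ is uniformly continuous on $X\times[-1,0]$. Hence $\sup_nd(p_n,q_n)\to0$ as $k\to\infty$. Finally $p_0$ and $q_0$ are on different leaves, because $x'$ is not in the $\Sigma$-orbit of $x$. This gives (c).
\end{proof}

\begin{lemma}\label{Lpseudo}
For every $k\ge2$ there are $x,x'\in X$ and a sequence $(t_n)_{n\in\Z}$ in $[-1,0]$ with the following properties. The configurations $x$ and $x'$ lie in different $\Sigma$-orbits, have the same component $y$, and coincide on $\{|j|<2^k\}$. Moreover,
$$
|t_{n+1}-t_n+\tau(T^nx,t_n)|\le\frac1{2^k-2}\qquad\text{for all } n.
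$$
\end{lemma}

\begin{proof}
Write $c_j=y(\cdot,j)$ for the columns of $y$. Let $\sigma$ be the shift on $\F_2^\Z$ and $u=1+\sigma$. Then \eqref{rule1} reads
\begin{equation}\label{columns}
c_{j+1}=uc_j+c_{j-1}.
\end{equation}
Take the solution with $c_0=0$ and $c_1=w$, where $w$ is the indicator function of $2^k\Z$. For $j\ge0$ we have $c_j=P_jw$, where
$$
\begin{pmatrix}u&1\\1&0\end{pmatrix}^{j}=\begin{pmatrix}P_{j+1}&P_j\\P_j&P_{j-1}\end{pmatrix}.
$$
Squaring gives $P_{2j}=P_j(P_{j+1}+P_{j-1})=uP_j^2$. Since $u^{2^k}=1+\sigma^{2^k}$ in $\F_2[\sigma]$, we get
$$
P_{2^k}=u^{2^k-1}=1+\sigma+\dots+\sigma^{2^k-1}.
$$
So the column $c_{2^k}$ consists of ones, and its vertical edges form a wire. Let $x=(y,0,0)$, and let $x'$ be obtained from $x$ by giving this wire the label $1$. Both belong to $X$, and they are in different $\Sigma$-orbits.

For $s\in[-1,0]$ the value $\tau(T^nx,s)$ involves only the columns $c_{-2}=uw$, $c_{-1}=w$, $c_0=0$ and $c_1=w$. It therefore vanishes unless $n\equiv-1$ or $n\equiv0$ modulo $2^k$. Put $t_{-1}=0$, and define $t_0$ and $t_1$ by the recursion in \eqref{traj}, so that $-1\le t_1\le t_0\le0$. Then return from $t_1$ to $t_{2^k-1}=0$ in $2^k-2$ equal steps, and extend the sequence with period $2^k$.
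\end{proof}

\subsection{True orbits}

In contrast with Lemma~\ref{Lpseudo}, a true orbit sees the whole configuration. Given a trajectory $(s_n)$, let $J_n=\lfloor s_n\rfloor$. We call $j-J_n$ the \emph{offset} of the site $(n,j)$, and let $\Omega(a,b)$ be the set of sites with offset in $[a,b]$. Since $0\le s_n-s_{n+1}\le1/2$,
\begin{equation}\label{slow}
J_n-J_{n+1}\in\{0,1\},\text{ and the value $1$ never occurs twice in a row.}
\end{equation}
We say that $x$ and $x'$ \emph{agree to radius $R$ at $(n,s)$} if $x(i,j)=x'(i,j)$ whenever $i\in\{n-1,n\}$ and $|j-s|\le R$.

\begin{lemma}\label{Lcode}
There is an integer $m\ge1$ such that the following holds for all $x,x'\in X$ and $s\in\R$, where $(s_n)$ is the trajectory of $(x,s)$.
\begin{enumerate}
\item[{\rm(a)}] If $x=x'$ on $\Omega(0,1)$, then $x=x'$.
\item[{\rm(b)}] If $x$ and $x'$ agree to radius $3$ at $(n,s_n)$ for all $|n|<m$, then they agree to radius $4$ at $(0,s)$.
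\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Sublemma~\ref{SLext} below, $y=y'$. So the two configurations have the same wires. By Sublemma~\ref{SLwire} below, each wire has an edge that ends in $\Omega(0,1)$. Hence each wire has the same label in $x$ and in $x'$.

(b) Suppose that the statement fails for every $m$. We may take the corresponding values of $s$ in $[0,1]$, and pass to a limit $(x,x',s)$. Then $x\ne x'$, because at each stage the two configurations differ inside a fixed finite set. Each $s_n$ depends continuously on $(x,s)$, so $x(n,j)=x'(n,j)$ whenever $|j-s_n|<3$. This contradicts (a).
\end{proof}

\begin{lemma}\label{Lglue}
Let $x_n\in X$ and $s_n\in\R$, $n\in\Z$, satisfy $s_{n+1}=s_n-\tau(T^nx_n,s_n)$. Suppose that $x_n$ and $x_{n+1}$ agree to radius $10$ at $(n+1,s_n)$ for every $n$. Then there is $x\in X$ such that $(s_n)$ is the trajectory of $(x,s_0)$, and $x$ agrees with $x_n$ to radius $4$ at $(n,s_n)$ for every $n$.
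\end{lemma}

\begin{proof}
The numbers $J_n=\lfloor s_n\rfloor$ satisfy \eqref{slow}. On $\Omega=\Omega(-5,5)$ define $x(n,j)=x_n(n,j)$. By hypothesis, $x=x_n$ on the rows $n-1$, $n$ and $n+1$ of $\Omega$. Hence every instance of \eqref{rule1} that involves only sites of $\Omega$ is satisfied. By Sublemma~\ref{SLext}, the component $y$ extends to a solution of \eqref{rule1} on $\Z^2$, and $(s_n)$ is a trajectory for it.

By Sublemma~\ref{SLwire}, the edges of a wire that end in $\Omega$ form a nonempty connected piece of that wire. Two consecutive edges of this piece have the same label, since some $x_n$ coincides with $x$ at both of their endpoints and satisfies \eqref{rule2}. We give this label to the whole wire. This defines $x\in X$. The sites involved in agreement to radius $4$ at $(n,s_n)$ all lie in $\Omega$, so the last assertion holds.
\end{proof}

\begin{sublemma}\label{SLext}
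Let $(J_n)$ satisfy \eqref{slow}, and let $a<b$ be integers. Suppose that a function $y:\Omega(a,b)\to\F_2$ satisfies every instance of \eqref{rule1} whose four sites lie in $\Omega(a,b)$. Then $y$ extends uniquely to a solution of \eqref{rule1} on $\Z^2$.
\end{sublemma}

\begin{proof}
If $(n,j)$ has offset $c$, then the sites of the instance at $(n,j)$ have offsets $c-1$, $c$, $c+1$ and $c+J_n-J_{n+1}$. So this instance lies in $\Omega(a,b)$ exactly when $a<c<b$.

Passing to $\Omega(a-1,b)$ adds, for each $n$, one unknown and one equation, which determines it. Passing to $\Omega(a,b+1)$ also adds one unknown and one equation for each $n$. The $n$-th equation involves the $n$-th unknown. It involves the next unknown only if $J_n-J_{n+1}=1$, and in that case \eqref{slow} shows that the next equation determines the next unknown by itself. So there is again a unique solution. We conclude by induction.
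\end{proof}

\begin{sublemma}\label{SLwire}
Let $y$ be a solution of \eqref{rule1}, and $(s_n)$ a trajectory for it. Along any wire, the offset of the endpoint of an edge is nondecreasing and takes every integer value.
\end{sublemma}

\begin{proof}
A horizontal step raises the offset by $1$, and a vertical step raises it by $J_n-J_{n+1}\in\{0,1\}$. So it is enough to show that the offset is not eventually constant in either direction.

Suppose that it is eventually constant in the forward direction. Then the wire is eventually vertical, so some column of $y$ equals $1$ for all large $n$. Also $J_n$ equals a constant $J$ for all large $n$. The monotone sequence $s_n$ therefore converges. Since $\chi=1$ on $[-1,1]$, for large $n$ we have
$$
\kappa\max\{y(n,J),\,y(n,J+1)\}\le s_n-s_{n+1}\longrightarrow0.
$$
Thus the columns $c_J$ and $c_{J+1}$ vanish for all large $n$. By \eqref{columns} and induction, each column vanishes for all sufficiently large $n$. This is a contradiction. The backward direction is treated in the same way, with $n\to-\infty$.
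\end{proof}

\subsection{Smooth realization}

\begin{lemma}\label{Lreal}
Let $m$ be given by Lemma~\ref{Lcode}, let $\dim M\ge5$ and let $1\le r<\infty$. There are $f\in\Diff^\infty(M)$, isotopic to the identity, and a topological embedding $\Phi:Z\to M$ with $f\circ\Phi=\Phi\circ G^m$, such that the following holds. The curves $s\mapsto\Phi[x,s]$ are $C^r$ immersions, with derivatives continuous in $(x,s)$. They form an invariantly oriented lamination of $\Lambda=\Phi(Z)$ that satisfies {\rm(a)} and {\rm(b)} of Theorem A.
\end{lemma}

\begin{proof}
\emph{Step 1. An embedding in high dimension.}
Take a $C^\infty$ function $\chi_0:\R\to[0,1]$, supported in $(-1/2,1/2)$ and equal to $1$ on $[-1/4,1/4]$. Define $\omega:Z\to[0,1]^{78}$ by
$$
\omega[x,s]=\Bigl(\sum_{j\in\Z}\chi_0(s-j-l/2)\,x(i,j)\Bigr)_{i\in\{-1,0\},\ -6\le l\le6}.
$$
Each sum has at most one nonzero term. In the maximum norm we have
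\begin{equation}\label{omega}
\|\omega[x,s]-\omega[x',s]\|=
\begin{cases}
0&\text{if $x,x'$ agree to radius $4$ at $(0,s)$,}\\
1&\text{if they do not agree to radius $3$ at $(0,s)$.}
\end{cases}
\end{equation}
Let $\bar\omega=(\omega,\omega\circ G,\dots,\omega\circ G^{m-1})$. For a large number $\lambda>2$, put
$$
U(p)=\sum_{k\ge0}\lambda^{-k}\bar\omega(G^{mk}p),\qquad
V(p)=\sum_{k\ge1}\lambda^{-k}\bar\omega(G^{-mk}p).
$$
By the chain rule, the derivatives of order at most $r$ of $s\mapsto\bar\omega(G^{mk}[x,s])$ are bounded by $B^{|k|+1}$, for some $B=B(r,m)$. We take $\lambda>2B$. Then both series converge uniformly together with these derivatives.

We claim that $(\theta,U,V)$ is injective. Let $p=[x,s]$ and $p'=[x',s]$ with $x\ne x'$, and let $(s_n)$ and $(s_n')$ be the two trajectories. By Lemma~\ref{Lcode}(a) there is a time $n_0$ at which $x$ and $x'$ do not agree to radius $3$ at $(n_0,s_{n_0})$. Choose it with $|n_0|$ minimal.

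The steps of the trajectory into and out of $s_n$ involve only the rows $n-1$ and $n$, at positions within $5/2$ of $s_n$. So $s_n'=s_n$ together with agreement to radius $3$ at $(n,s_n)$ implies $s'_{n\pm1}=s_{n\pm1}$. Hence $s_n'=s_n$ for $|n|\le|n_0|$. Let $\Delta_n=\omega(G^np)-\omega(G^np')$. By \eqref{omega} and Lemma~\ref{Lcode}(b),
$$
\|\Delta_{n_0}\|=1,\qquad\Delta_n=0\quad\text{for }|n|\le|n_0|-m,
$$
and $\|\Delta_n\|\le1$ for all $n$.

Suppose that $n_0=mk_0+i\ge0$, with $0\le i<m$. The $i$-th block of $U(p)-U(p')$ is $\sum_{k\ge0}\lambda^{-k}\Delta_{mk+i}$. The terms with $k<k_0$ vanish, so its norm is at least $\lambda^{-k_0}(1-(\lambda-1)^{-1})>0$. If $n_0<0$, write $n_0=-mk_0+i$ with $k_0\ge1$ and $0\le i<m$, and argue in the same way with $V$. This proves the claim.

\medskip
\emph{Step 2. Reduction to dimension five.}
By \eqref{rule1} and \eqref{rule2}, the restriction of a configuration to a square is determined by its values on the boundary of the square. For $s\in[0,1]$, the first $k$ terms of $U$ and $V$ involve only a square of side $O(mk)$. So as $x$ varies, these partial sums give at most $A^k$ different functions of $s\in[0,1]$, where $A$ depends only on $m$. The functions are uniformly Lipschitz, and the tails are $O(\lambda^{-k})$. It follows that the image of $(\theta,U,V)$ and the set
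$$
Q=\{U(p)-U(p'):\theta(p)=\theta(p')\}\cup\{V(p)-V(p'):\theta(p)=\theta(p')\}
$$
have upper box dimension at most $1+2\log A/\log\lambda$. We fix $\lambda$ so large that this number is less than $2$, and also $\lambda>2^{mr+1}$.

By Sublemma~\ref{SLgen} below, there is a linear map $L:\R^{78m}\to\R^2$ that vanishes at no nonzero point of $Q$. Then
$$
\Phi=(\theta,LU,LV):Z\longrightarrow N:=\R/\Z\times\R^2\times\R^2
$$
is an embedding, and $\Lambda=\Phi(Z)$ has upper box dimension less than $2$. The leaves of $Z$ are sent to $C^r$ curves along which $d\theta/ds=1$. They form a lamination whose transversals are homeomorphic to $X$. By compactness:
\begin{quote}
$(*)$ For every $R$ there is $\delta>0$ such that $\|\Phi[x,s]-\Phi[x',s]\|<\delta$ implies $x=x'$ on $\{|n|\le R,\ |j-s|\le R\}$.
\end{quote}

\emph{Step 3. The map near $\Lambda$.}
Put $D[x,s]=s_0-s_m$ and $W=L\bar\omega$. These functions are smooth in $s$, and they involve only sites with $|n|\le m+1$ and $|j-s|\le m+4$. Let $O_\delta$ be the set of $z\in N$ for which some $p\in Z$ satisfies $\theta(p)=\theta(z)$ and $\|z-\Phi(p)\|<\delta$. It is an open neighborhood of $\Lambda$. For small $\delta$, property $(*)$ shows that $D(p)$ and $W(p)$ do not depend on the choice of $p$. We denote these values by $\tilde D(z)$ and $\tilde W(z)$. When $z$ moves slightly, we may move $p$ along its leaf. Therefore $\tilde D$ and $\tilde W$ are locally smooth functions of $\theta$ alone.

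For $0\le t\le1$ define on $O_\delta$
$$
F_t(\theta,u,v)=\bigl(\theta-t\tilde D,\ \lambda^t(u-t\tilde W),\ \lambda^{-t}(v+t\tilde W)\bigr),
$$
and let $F=F_1$. The definitions of $U$ and $V$ give $F\circ\Phi=\Phi\circ G^m$. We have $1-\partial_\theta\tilde D=\partial s_m/\partial s\in[2^{-m},2^m]$, so every $F_t$ is a local diffeomorphism.

The $u$-plane and the $v$-plane are invariant under $DF$, and are multiplied by $\lambda$ and $\lambda^{-1}$. On the tangent lines to the leaves, measured with $|d\theta|$, the derivative acts by a factor in $[2^{-m},2^m]$. Since $\lambda>2^{mr+1}$, the map $F$ is $r$-normally hyperbolic at the lamination. It preserves the orientation of the leaves.

\medskip
\emph{Step 4. Extension to $M$.}
The maps $F_0=\mathrm{id}$ and $F_1$ are injective on $\Lambda$. We correct the intermediate ones. Let $\iota:N\to\R^6$ be a smooth embedding. For a linear map $P:\R^6\to\R^5$ put
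$$
\hat F_t=F_t+t(1-t)P\iota,
$$
using the group structure of $N$. The set $[0,1]\times\Lambda\times\Lambda$ has upper box dimension less than $5$. Apply Sublemma~\ref{SLgen} to it, with
$$
a(t,z,z')=F_t(z)-F_t(z'),\qquad b(t,z,z')=t(1-t)(\iota(z)-\iota(z')).
$$
We obtain arbitrarily small $P$ for which every $\hat F_t$ is injective on $\Lambda$. For such $P$ the map $(t,z)\mapsto(t,\hat F_t(z))$ is a local diffeomorphism near the compact set $[0,1]\times\Lambda$, and is injective on that set. Hence it is injective on a neighborhood of that set. Thus $\hat F_t$ is an isotopy of embeddings of a neighborhood of $\Lambda$, from the inclusion to $F$.

Let $l=\dim M-5$. Multiply this isotopy by $\lambda^{-t}\mathrm{id}$ on $\R^l$, and cut off the vector field that generates it. We get a compactly supported diffeomorphism of $N\times\R^l$, isotopic to the identity with compact support, which equals $F\times\lambda^{-1}\mathrm{id}$ near $\Lambda\times\{0\}$. Since $N\times\R^l$ is diffeomorphic to an open subset of $M$, extension by the identity gives $f$. Property (a) follows from Step 3.

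\medskip
\emph{Step 5. Local maximality and coherence.}
The $\R^l$ coordinate vanishes along any full orbit near $\Lambda$. So let $(z_k)_{k\in\Z}$ be an orbit of $F$ in $O_{\delta'}$, where $\delta'$ is very small. Choose $p_k\in Z$ with $\theta(p_k)=\theta(z_k)$ and $\|z_k-\Phi(p_k)\|<\delta'$. The functions $\tilde D$ and $\tilde W$ take the same values at $z_k$ and at $\Phi(p_k)$. Hence $G^mp_k$ and $p_{k+1}$ have the same $\theta$, and their images under $\Phi$ are within $(\lambda+1)\delta'$ of each other.

We can therefore choose representatives $p_k=[T^{mk}x^{(k)},s_{mk}]$ and numbers $s_n$, $n\in\Z$, such that
$$
s_{n+1}=s_n-\tau(T^nx_n,s_n),\qquad\text{where } x_n=x^{(k)}\text{ for } mk\le n<m(k+1).
$$
By $(*)$, the hypothesis of Lemma~\ref{Lglue} holds if $\delta'$ is small. Let $x$ be given by that lemma, and let $p=[x,s_0]$. By \eqref{omega}, the functions $\theta$, $D$ and $W$ have the same values at $G^{mk}p$ and at $p_k$. So the differences $z_k-\Phi(G^{mk}p)$ have zero $\theta$-component, and their $(u,v)$-components form a bounded orbit of $(u,v)\mapsto(\lambda u,\lambda^{-1}v)$. They must vanish. Thus $z_0\in\Lambda$, and $\Lambda$ is locally maximal.

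Finally, every point of $W^{cu}_\loc(p)\cap W^{cs}_\loc(q)$ has its full orbit close to $\Lambda$, and hence lies in $\Lambda$. By transversality this intersection is locally a $C^1$ arc. Since $X$ is totally disconnected, a short arc in $\Lambda$ lies in a plaque. So the lamination is dynamically coherent.
\end{proof}

\begin{sublemma}\label{SLgen}
Let $Q$ be a compact metric space of upper box dimension less than $k$. Let $a$ be a Lipschitz map from $Q$ to $\R^k$ or to $\R/\Z\times\R^{k-1}$, and let $b:Q\to\R^l$ be Lipschitz. Then for almost every linear map $P:\R^l\to\R^k$ we have $a(q)+Pb(q)\ne0$ at all $q$ with $b(q)\ne0$.
\end{sublemma}

\begin{proof}
It suffices to fix $c>0$ and to consider only $\|P\|\le1/c$ and $\|b(q)\|\ge c$. Cover the set of these $q$ by $o(\ve^{-k})$ balls of radius $\ve$ centered in it. If $a+Pb$ vanishes somewhere in one of the balls, then it is $O(\ve)$ at the center. For a given center, this confines $P$ to a set of measure $O(\ve^k)$. Sum over the balls and let $\ve\to0$.
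\end{proof}

\section{Persistence implies plaque expansivity}\label{SNec}

In this section $f$ and $\cL$ are as in Theorem B, and $C$ denotes constants that depend only on them. For small $\rho$ let
$$
\Delta_\rho=\{(p,q)\in\Lambda\times\Lambda:q\in W^u_\rho(p)\}.
$$
We let $f$ act on pairs diagonally, so that $f^{-1}\Delta_\rho\subset\Delta_{\nu\rho}$.

For $(p,q)\in\Delta_\rho$ and small $t$, let $q_t$ be the point of $W^u_\loc(\varphi_tp)\cap W^{cs}_\loc(q)$. It lies on the arc $W^{cu}_\loc(p)\cap W^{cs}_\loc(q)$ through $q$. By dynamical coherence, $q_t$ is therefore the unique point of the plaque of $q$ on $W^u_\loc(\varphi_tp)$, and $q_t\in\cL_{C(|t|+\rho)}(q)$. Hence
$$
\Psi_t(p,q)=(\varphi_tp,\,q_t)
$$
is a continuous local flow on such pairs. It preserves the diagonal and its complement. The map $f$ sends orbit segments of $\Psi$ to orbit segments, and preserves their orientation.

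\begin{proof}[Proof of Theorem B]
Suppose that $\cL$ is $C^r$-persistent and not plaque expansive. We choose constants in the following order, so that they serve for both $f$ and $f^{-1}$.

First fix a small $\delta$ with $K\delta\le1/2$, where $K$ is the constant of Lemma~\ref{Lest} below. Next take $\rho$, $\eta$ and $\cU$ for which Lemma~\ref{Lest} and Lemma~\ref{Lchord} hold, with $\rho$ so small that $p\xrightarrow{\,t\,}\varphi_t(p)$ for all $p\in\Lambda$ and $|t|\le\rho$. Take $\rho'$ much smaller than $\rho$, so that each of the finitely many quantities $C\rho'$ below is less than $\rho$. Reduce $\eta$ so that $\eta\le\rho'$.

Let $\psi_t$ be the flow of a $C^\infty$ vector field on $M$ that is within $\delta/2$ of $e$ on $\Lambda$. Take $a\in(0,\rho')$ so small that the following conditions hold.
\begin{enumerate}
\item[(i)] $\psi_{\pm a}(p)\xrightarrow{\,\mp a\,}p$ for all $p\in\Lambda$.
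\item[(ii)] $\Psi_t(\Delta_{\rho'})\subset\Delta_{\rho'/\nu}$ for $|t|\le2a$.
\item[(iii)] The maps $\psi_{\pm a}\circ f$ belong to $\cU$ and admit $\eta$-continuations.
\end{enumerate}
Condition (iii) can also be met for $f^{-1}$. Indeed, $\psi_{\pm a}\circ f^{-1}$ is the inverse of $f\circ\psi_{\mp a}$, and an $\eta$-continuation for a map is a $C\eta$-continuation for its inverse.

Apply Lemma~\ref{Lray} below with $\ve=a/2$. Our choices are symmetric, so we may assume that its conclusion holds for $f$ and the given orientation. Let $P_n$ and $t_n$ be the resulting sequences, and let $x_n$ be the first entry of $P_n$. Let $g=\psi_a\circ f$, and let $h$ be an $\eta$-continuation for $g$. We shall show that $h$ is not injective.

Put $p=\varphi_1(x_0)$ and $z_n=g^nh(p)=h(g_*^np)$ for $n\in\Z$. By the intermediate value theorem there are $p_n\in\cL_{C\eta}(g_*^np)$ with $[z_n,p_n]\in E^s\oplus E^u$. Then $p_{n+1}=\varphi_{\sigma_n}f(p_n)$ with $|\sigma_n|\le C\eta$, and
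$$
g(p_n)\xrightarrow{\,-a\,}f(p_n)\xrightarrow{\,\sigma_n\,}p_{n+1}.
$$
Lemma~\ref{Lest}, with $w_n=p_n$ and $b=a$, gives
\begin{equation}\label{drift}
a/2\le\sigma_n\le3a/2\qquad\text{for all } n\in\Z.
\end{equation}

We have $p_0=\varphi_{l_0}(x_0)$ with $l_0\ge0$. Since $f$ preserves the orientation and $\sigma_n\ge a/2\ge t_n$, induction gives $p_n=\varphi_{l_n}(x_n)$ with $l_n\ge0$ for all $n\ge0$. More precisely, the pairs $Q_n=\Psi_{l_n}P_n$ satisfy
\begin{equation}\label{Qn}
Q_{n+1}=\Psi_{\sigma_n}(fQ_n).
\end{equation}
By Lemma~\ref{Lray} they lie in $\Delta_{\rho'}$, and $Q_0$ is not on the diagonal. For $n<0$ define $Q_n=f^{-1}\Psi_{-\sigma_n}Q_{n+1}$. By (ii) and \eqref{drift}, these pairs also lie in $\Delta_{\rho'}$. Thus \eqref{Qn} holds for all $n\in\Z$, and $Q_n=(p_n,q_n)$, where $(q_n)$ is a center $C\rho'$-pseudo-orbit.

Now $d(h(q_n),z_n)\le C\rho'$. By the intermediate value theorem again, there are $q_n'\in\cL_{C\rho'}(q_n)$ with $[z_n,h(q_n')]\in E^s\oplus E^u$. Then $q'_{n+1}\in\cL_{C\rho'}(g_*q_n')$. By Lemma~\ref{Lchord},
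$$
g(h(q_n'))=h(g_*q_n')\xrightarrow{\,\sigma_n'\,}h(q_{n+1}')\qquad\text{with }|\sigma'_n|\le C\rho'.
$$
Lemma~\ref{Lest}, with $w_n=h(q_n')$ and $b=0$, gives $h(q_0')=z_0=h(p)$.

If $q_0'=p$, then $q_0\in\cL_{C\rho'}(p_0)$. This is impossible, since $q_0\in W^u_{\rho'}(p_0)\setminus\{p_0\}$ and this disc meets $\cL_{C\rho'}(p_0)$ only at $p_0$. So $h$ is not injective, which is a contradiction.
\end{proof}

\begin{lemma}\label{Lest}
There is $K>0$ such that for every small $\delta>0$ there are $\rho>0$ and a $C^1$ neighborhood $\cU$ of $f$ with the following property. Let $(z_n)_{n\in\Z}$ be an orbit of $g\in\cU$ within distance $\rho$ of $\Lambda$. Let $w_n$ be points such that $\xi_n=[z_n,w_n]\in E^s\oplus E^u$ and $\|\xi_n\|\le\rho$. Suppose that
$$
g(w_n)\xrightarrow{\,-b\,}u_n\xrightarrow{\,\sigma_n\,}w_{n+1}
$$
for some points $u_n$ and numbers $b,\sigma_n\in[-\rho,\rho]$. Then
$$
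\sup_n\|\xi_n\|+\sup_n|\sigma_n-b|\le K\delta|b|.
$$
\end{lemma}

\begin{proof}
If $\rho$ and $\cU$ are small, then in the exponential chart at $z_{n+1}$ we have
$$
\xi_{n+1}=D_{z_n}g\,\xi_n+(\sigma_n-b)\,e(z_{n+1})+r_n,\qquad
\|r_n\|\le C\delta(\|\xi_n\|+|\sigma_n|+|b|).
$$
By continuity, we may also assume that $\zeta=D_{z_n}g\,\xi_n$ satisfies
$$
\|\zeta^s\|\le\nu\|\xi_n^s\|+\delta\|\xi_n\|,\qquad
\|\zeta^u\|\ge\nu^{-1}\|\xi_n^u\|-\delta\|\xi_n\|,\qquad
|\zeta^c|\le\delta\|\xi_n\|.
$$
Let $S_s$, $S_u$ and $S_c$ be the suprema of $\|\xi_n^s\|$, $\|\xi_n^u\|$ and $|\sigma_n-b|$, and let $S$ be their sum. Taking the three components of the equation, we find
$$
S_s\le\nu S_s+R,\qquad S_u\le\nu S_u+R,\qquad S_c\le R,
$$
where $R=C\delta(S+|b|)$. Hence $S\le3C\delta(S+|b|)/(1-\nu)$. For small $\delta$ this gives the lemma, with $K=6C/(1-\nu)$.
\end{proof}

\begin{lemma}\label{Lchord}
For every small $\delta>0$ there are $\rho,\eta>0$ and a $C^1$ neighborhood $\cU$ of $f$ with the following property. If $h$ is an $\eta$-continuation for $g\in\cU$, then for all $q\in\Lambda$ and $|t|\le\rho$ there is $\sigma\in\R$ with $h(q)\xrightarrow{\,\sigma\,}h(\varphi_tq)$.
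\end{lemma}

\begin{proof}
Let $\zeta=\zeta(q,t)=[h(q),h(\varphi_tq)]$. If $\rho$ is small and $\eta\le\rho$, then
\begin{equation}\label{chord}
\|\zeta-te\|\le\delta^2|t|+C\eta.
\end{equation}
It suffices to show that $\|\zeta^s\|+\|\zeta^u\|\le\delta|\zeta^c|$, for then we take $\sigma=\zeta^c$. Suppose that this fails. Passing to the inverse maps if necessary, we may assume that $\zeta$ is a nonzero vector of the cone
$$
\mathcal C=\{\|\zeta^u\|\ge\|\zeta^s\|,\ \ \|\zeta^u\|\ge\delta|\zeta^c|/2\}.
$$
For small $\delta$, the conditions $\zeta\in\mathcal C$ and \eqref{chord} force $|t|\le C\eta/\delta$.

The map $g$ sends the two points $h(q)$ and $h(\varphi_tq)$ to $h(q')$ and $h(\varphi_{t'}q')$, where $q'=g_*q$ and $|t'|\le C|t|+2\eta$. If $\eta$ is small, then $|t'|\le\rho$. If $\rho$ and $\cU$ are small in terms of $\delta$, normal hyperbolicity shows that $\zeta(q',t')$ is again in $\mathcal C$, and that its unstable component is at least $\nu^{-1/2}$ times as long as that of $\zeta$. The argument can thus be repeated indefinitely. The resulting vectors are bounded and grow exponentially, which is absurd.
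\end{proof}

\begin{lemma}\label{Lray}
Suppose that $\cL$ is not plaque expansive, and let $\ve>0$. After possibly replacing $f$ by $f^{-1}$ and reversing the orientation, there are pairs $P_n$, $n\ge0$, off the diagonal, and numbers $|t_n|\le\ve$, such that $P_{n+1}=\Psi_{t_n}(fP_n)$ and
$$
\Psi_tP_n\text{ is defined and lies in }\Delta_\ve\qquad\text{for all } t\ge0,\ n\ge0.
$$
\end{lemma}

\begin{proof}
We may assume that $\ve$ is small. There is $\rho_0>0$ such that for every $\ve'>0$ we can find center $\ve'$-pseudo-orbits $(x_n)$ and $(y_n)$ that are $\ve'$-close, with $y_0\notin\cL_{\rho_0}(x_0)$. By dynamical coherence, the points
$$
x_n'=W^u_\loc(x_n)\cap W^{cs}_\loc(y_n),\qquad
y_n'=W^s_\loc(y_n)\cap W^{cu}_\loc(x_n)
$$
lie on one arc $\Gamma_n\subset W^{cu}_\loc(x_n)\cap W^{cs}_\loc(y_n)$ of a leaf. If $x_0'=x_0$ and $y_0'=y_0$, then $y_0\in\cL_{C\ve'}(x_0)$, which is false for small $\ve'$. Replacing $f$ by $f^{-1}$ and exchanging the two sequences if necessary, we assume that $x_0'\ne x_0$.

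Put $P_n=(x_n,x_n')\in\Delta_{C\ve'}$. Since $f(x_n')\in\Gamma_{n+1}$, we have $P_{n+1}=\Psi_{t_n}(fP_n)$ with $|t_n|\le C\ve'$. Let $\gamma_n$ be the corresponding orbit segment of $\Psi$ from $fP_n$ to $P_{n+1}$. We take $\ve'$ so small that $|t_n|\le\ve$ and $\gamma_n\subset\Delta_\ve$ for all $n$.

The set $f^{-n-1}\gamma_n$ is an orbit segment of $\Psi$ in $\Delta_{\nu^{n+1}\ve}$, joining $f^{-n}P_n$ to $f^{-n-1}P_{n+1}$. These segments fit together. So there are real numbers $u_n$, with $u_0=0$, such that $f^{-n}P_n=\Psi_{u_n}P_0$ and
\begin{equation}\label{sweep}
f^n\Psi_uP_0\in\Delta_{\nu^{k+1-n}\ve}\qquad\text{if $0\le n\le k$ and $u$ is between $u_k$ and $u_{k+1}$.}
\end{equation}

The sequence $(u_n)$ is unbounded. Otherwise let $u$ be a limit point of it. The orbit of $P_0$ stays in $\Delta_\ve$ on the interval swept out by the $u_n$, so $\Psi_uP_0$ is defined. By \eqref{sweep} with $n=0$ it lies on the diagonal, whereas $P_0$ does not.

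Reversing the orientation if necessary, we assume that $(u_n)$ is unbounded above. Then every $u\ge u_n$ lies between $u_k$ and $u_{k+1}$ for some $k\ge n$. By \eqref{sweep}, $f^n\Psi_uP_0\in\Delta_\ve$. As $u$ runs over $[u_n,\infty)$, this pair runs over the whole forward $\Psi$-orbit of $P_n$.
\end{proof}

\section{Applications to persistence}\label{SApp}

\subsection{A lamination that does not persist}

\begin{proof}[Proof of Theorem C]
The lamination of Theorem A is normally hyperbolic, dynamically coherent and invariantly oriented, and it is not plaque expansive. By Theorem B with $r=\infty$, it is not $C^\infty$-persistent. This is the assertion.
\end{proof}

\subsection{One dimensional center foliations}

\begin{proof}[Proof of Theorem D]
The theorem of Hirsch, Pugh and Shub shows that (a) implies (b), and (b) clearly implies (c). By \cite[Proposition 3]{PSW}, the center foliation of a dynamically coherent partially hyperbolic diffeomorphism is a dynamically coherent lamination in the sense of Section~\ref{DSN}. So (c) implies (a) by Theorem B.

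For the last assertion we use the foliation stability theorem (\cite[Theorem 7.1]{HPS}, \cite[Theorem 1]{PSW}). It states that if a normally hyperbolic foliation is plaque expansive, then every $C^1$-close diffeomorphism has a normally hyperbolic, plaque expansive foliation leaf conjugate to it. That foliation is in turn $C^1$-persistent.
\end{proof}

\end{document}
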